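\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bs}{\mathbf s}
\newcommand{\mm}{\mathfrak m}

\title[Schr\"odinger flows with generic boundary data]{Global dynamics of Schr\"odinger map flows on the hyperbolic plane with generic boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger map flow, hyperbolic plane, harmonic maps, soliton resolution, stability}

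\begin{document}

\begin{abstract}
We study Schr\"odinger maps from the hyperbolic plane into the sphere or the hyperbolic plane, without symmetry. We prove that for generic boundary data at infinity every smooth solution with precompact orbit is a harmonic map, whatever its energy. This has two consequences for such boundary data. First, every global solution that is bounded in Sobolev norms converges locally to a harmonic map along a sequence of times, and it approaches the set of harmonic maps uniformly unless part of it escapes to spatial infinity without dispersing. Second, every strictly stable harmonic map is asymptotically stable, with no assumption on eigenvalues, resonances or the Fermi golden rule.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal N$ be $\mathbb S^2$ or $\HH$, with curvature $\kappa=\pm1$ and complex structure $J$. We realize $\mathcal N$ in $\{\langle p,p\rangle=\kappa\}\subset\R^3$, using the Euclidean or the Minkowski form. A Schr\"odinger map $u:I\times\HH\to\mathcal N$ is a solution of
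\begin{equation}\label{SM}
\partial_tu=J\widetilde\nabla^j\partial_ju .
\end{equation}
The energy $E(u)=\frac12\int|du|^2$ is conserved, and the stationary solutions are the harmonic maps. Since $E$ is conformally invariant, a map of finite energy has boundary data $\varphi:\mathbb S^1\to\mathcal N$ on the circle at infinity. These data are preserved by the flow.

The basic question is whether solutions relax to harmonic maps. For wave maps on $\HH$ this soliton resolution conjecture was formulated by Lawrie, Oh and Shahshahani \cite{LOS2,LOS3}, who proved it in the equivariant class for a range of boundary data. For \eqref{SM} the known results are perturbative. Lawrie, L\"uhrmann, Oh and Shahshahani \cite{LLOS} proved asymptotic stability of equivariant harmonic maps whose linearized operator has no gap eigenvalue and no threshold resonance. Li \cite{Li} treated holomorphic maps into non-positively curved surfaces and small harmonic maps into K\"ahler manifolds. Gap eigenvalues do occur for $\mathbb S^2$ \cite{LOS1}, and \cite{LLOS} conjectures that asymptotic stability persists in their presence.

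The obstruction, for small and for large solutions, is the possible existence of time dependent solutions that do not radiate. For small solutions they are usually excluded by assuming a Fermi golden rule \cite{Si,SW,BC}. Large solutions of non-integrable Schr\"odinger equations are in some cases known to approach a set of non-radiating solutions \cite{T}, but that set has rarely been identified when it is not trivial. On $\R^2$, moving solitary waves for \eqref{SM} with target $\mathbb S^2$ exist even below the energy of the harmonic spheres \cite{CH,W}. In this paper we identify the non-radiating solutions on $\HH$, at all energies, for generic $\varphi$.

\textbf{Throughout, we fix an integer $k\ge2$ and $\sigma\in(0,\frac12)$.} We view $\HH$ as the unit disc $\mathbb D$ and call a harmonic map $Q$ \emph{admissible} if $Q\in C^{k,\sigma}(\overline{\mathbb D})$. Every $\varphi\in C^{k,\sigma}(\mathbb S^1;\mathcal N)$ has an admissible extension, for instance an energy minimizer \cite{Mo,SU}. A smooth solution on an interval $I$ is called \emph{bounded} if $\sup_{t\in I}\|u(t)-Q\|_{H^j}<\infty$ for every $j$.

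Fix an even real function $\varsigma\in C_c^\infty(-1,1)$ with $\varsigma(0)=1$. For an integer $\ell\ge4$, let $\Pi^\pm_\ell$ be the Fourier multiplier on $\mathbb S^1$ with symbol $m\mapsto\varsigma((m\mp\ell)/\sqrt\ell)$. We extend $\langle\cdot,\cdot\rangle$ complex bilinearly.

\begin{Definition}
A map $\varphi\in C^{k,\sigma}(\mathbb S^1;\mathcal N)$ is \emph{rough} if, along some sequence $\ell\to\infty$,
\begin{equation}\label{rough}
\min_{\theta,\pm}\big|\big\langle\Pi^+_\ell\varphi^{(k)}(\theta),\varphi'(\theta)\pm iJ\varphi'(\theta)\big\rangle\big|\ge\ell^{-\sigma-o(1)} .
\end{equation}
\end{Definition}

Thus $\varphi$ is an immersion which is nowhere smoother than $C^{k,\sigma}$, in a uniform way. This is the typical behavior.

\begin{Proposition}\label{generic}
The rough maps contain a dense $G_\delta$ subset of the closure of $C^\infty(\mathbb S^1;\mathcal N)$ in $C^{k,\sigma}$. Moreover, if $\varphi_0$ is a smooth immersion and $\epsilon\ne0$ is small, then $\varphi_0\big(\theta+\epsilon\sum_{j\ge1}2^{-j(k+\sigma)}\cos2^j\theta\big)$ is rough.
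\end{Proposition}

Our main result is the following rigidity theorem.

\begin{Theorem}\label{A}
Let $Q$ be an admissible harmonic map with rough boundary data. Let $u$ be a bounded solution of \eqref{SM} on $\R$ such that $\{u(t)-Q:t\in\R\}$ is precompact in $L^2$. Then $u$ is independent of $t$, and so is a harmonic map.
\end{Theorem}

Let $\mathcal H_Q$ be the set of harmonic maps $Q'$ with $Q'-Q\in H^\infty:=\bigcap_jH^j$. For $\mathcal N=\HH$ we have $\mathcal H_Q=\{Q\}$, because the distance between two harmonic maps is subharmonic.

\begin{Theorem}\label{B}
Let $Q$ be as in Theorem \ref{A}, and let $u$ be a bounded solution of \eqref{SM} on $[0,\infty)$, of arbitrary size.
\begin{itemize}
\item[(i)] There are $t_n\to\infty$ and $Q'\in\mathcal H_Q$ such that $u(t_n+t,x)\to Q'(x)$ in $C^\infty_{loc}(\R\times\HH)$.
\item[(ii)] Either
\begin{equation}\label{conv}
\lim_{t\to\infty}\inf_{Q'\in\mathcal H_Q}\|u(t)-Q'\|_{L^\infty}=0,
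\end{equation}
or there are $t_n\to\infty$ and $x_n\to\partial\mathbb D$ with $\inf_n|u(t_n,x_n)-Q(x_n)|>0$.
\end{itemize}
\end{Theorem}

Near a stable harmonic map no a priori bound has to be assumed. We call $Q$ \emph{strictly stable} if the second variation of $E$ at $Q$ is bounded below by $c\|\cdot\|^2_{L^2}$ for some $c>0$. This always holds for $\mathcal N=\HH$.

\begin{Theorem}\label{C}
Let $Q$ be an admissible, strictly stable harmonic map. If $u_0-Q\in H^\infty$ and $\|u_0-Q\|_{H^7}$ is sufficiently small, then \eqref{SM} has a unique global smooth solution with data $u_0$, and
\[
\sup_t\|u(t)-Q\|_{H^1\cap W^{4,\infty}}\lesssim\|u_0-Q\|_{H^7}.
\]
If the boundary data of $Q$ are rough, then $\|u(t)-Q\|_{L^\infty}\to0$ as $t\to\infty$.
\end{Theorem}

\begin{Remark}
Theorem \ref{C} allows any number of eigenvalues and resonances, and $Q$ need not be holomorphic or small. The equivariant maps $Q_\lambda:\HH\to\mathbb S^2$ are strictly stable, and have a gap eigenvalue for large $\lambda$ (see \cite{LLOS,LOS1}). The first assertion of Theorem \ref{C} applies to all of them. By the implicit function theorem, the second applies to the nearby harmonic maps obtained by a generic small change of the boundary data.
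\end{Remark}

\begin{Remark}
Theorem \ref{A} cannot be expected for all $\varphi$. For constant $\varphi$ and $\mathcal N=\HH$, rigid rotation about the boundary value reduces \eqref{SM} to $\Delta f+\omega\sinh f=0$, which is a mountain pass problem when $0<\omega<\frac14$. In the second case of Theorem \ref{B}(ii), recentring at $(t_n,x_n)$ gives in the limit a nonconstant solution with constant boundary data. We do not exclude such escaping solitons.
\end{Remark}

\begin{Remark}
We do not prove global regularity for large data; boundedness is a hypothesis in Theorem \ref{B}. We do not decide asymptotic stability for $C^\infty$ boundary data, such as those of $Q_\lambda$. In Theorem \ref{C} the smallness is in a stronger norm than in \cite{LLOS,Li}, and we do not claim scattering in the energy space.
\end{Remark}

\subsection{Outline of proof}
Section 2 derives the equation and defines non-radiating solutions. Section 3 describes them near the circle at infinity. Section 4 shows that they are stationary, and Section 5 deduces Theorems \ref{A} and \ref{B}. Sections 6 and 7 prove Theorem \ref{C}. The appendices contain the proof of Proposition \ref{generic} and the local theory.

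\subsection{Main ideas}
Let $y$ measure the distance to $\partial\mathbb D$. Even a large non-radiating solution is a small perturbation of $Q$ near $y=0$. There, its part of time frequency $\lambda$ can have a \emph{tail} of size $y^{s(\lambda)}$, where
\[
s(\lambda)=\tfrac12+\sqrt{\tfrac14-\lambda},\qquad\lambda\le\tfrac14 .
\]
It has no tail at frequencies $\lambda>\frac14$. Let $\lambda_*$ be the highest frequency with a tail.

If $\lambda_*>0$, the product of the squared tail with $dQ$ is a source at frequency $2\lambda_*$. We show by an explicit integral that a source with rough angular dependence must create a tail. This contradicts the choice of $\lambda_*$. If $\lambda_*\le0$, a tail at a frequency $\mu<0$ creates one at $-\mu$ in the same way, through the conjugate-linear term. If $\partial_tu$ has no tail at all, it vanishes by a Carleman estimate. The computation is always of second order, however small $\lambda_*$ is, and the interior of the disc never enters it.

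The use of an extreme frequency is inspired by the Titchmarsh argument of Komech and Komech \cite{KK} for point nonlinearities. That singularities force radiation is a known principle in linear scattering \cite{BPS,CV,BV}. The exponents $s(\lambda)$ are the indicial roots of \cite{MM}. Duhamel's formula from infinite time is used as in \cite{T}, and the Carleman step is modelled on \cite{EKPV}.

For Theorem \ref{C}, energy conservation controls the low frequencies, although they need not decay a priori. We add an artificial damping of these frequencies, and compensate for it by a forcing term which is smooth, localized and bounded in time. As in \cite{Li}, the loss of derivatives is handled by covariant energy and Morawetz estimates.

\medskip
{\bf Notations.} We write points of $\mathbb D$ as $e^{-y+i\theta}$. Then the metric is $(dy^2+d\theta^2)/\sinh^2y$ and $\Delta=\sinh^2y\,(\partial_y^2+\Omega^2)$, where $\Omega=\partial_\theta$. The distance to the origin is $r$, and $y\sim e^{-r}$ for $r\ge1$. Norms are hyperbolic, the product $\alpha\cdot\alpha'$ of one-forms is complex bilinear, and $|f|_j=\sum_{i\le j}|\nabla^if|$. We put $D_t=i\partial_t$, so that $e^{-i\lambda t}$ has frequency $\lambda$. With $\rho=(\cosh r)^{-1/8}$, set
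\[
\|f\|_{H^j_\pm}=\|\rho^{\mp1}f\|_{H^j},\qquad L^2_\pm=H^0_\pm,\qquad\|f\|_{C^j_+}=\|\rho^{-1}f\|_{W^{j,\infty}} .
\]
Let $\mm$ be the radial function with $\mm(0)=0$ and $\mm'(r)=(1-\frac12\rho^2)\tanh r$. A direct computation gives
\begin{equation}\label{convex}
|\nabla\mm|\le1,\qquad\nabla^2\mm\gtrsim\rho^2,\qquad\tfrac12\le\Delta\mm\lesssim1,\qquad|\Delta^2\mm|\lesssim\rho^2 .
\end{equation}

\section{Preliminaries on frames and dispersive estimates}

\subsection{The equation in a moving frame}
A function or tensor $f$ on $\R\times\HH$ is \emph{tame} if there is $C$ such that each of its space-time derivatives is $O(e^{Cr})$, uniformly in $t$. Its \emph{order} $\ord f$ is the supremum of the $b$ such that $f=O(e^{-br})$ uniformly in $t$. By interpolation on unit balls, derivatives of $f$ have order at least $\ord f$, while $\ord\Omega f\ge\ord f-1$. We write $O^*(y^b)$ for a tame function of order at least $b$.

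Choose a unit section $e$ of $Q^*T\mathcal N$ which is a smooth function of $(x,Q(x))$ for $x\in\overline{\mathbb D}$. One is obtained by projecting and normalizing a smooth approximation of a continuous unit section. Put
\[
\mathcal E=e+iJe,\qquad\psi=\langle dQ,\mathcal E\rangle,\qquad A=\langle de,Je\rangle,\qquad\nabla^A=\nabla+iA .
\]
By interior Schauder estimates, the Euclidean derivatives of $Q$ of order $j>k$ are $O(y^{k+\sigma-j})$. Hence $\psi$, $A$ and their covariant derivatives are $O(e^{-r})$, and
\begin{equation}\label{coef}
\ord\Omega^j(\psi,A)\ge1\quad(j<k),\qquad\ord\Omega^k(\psi,A)\ge\sigma .
\end{equation}

Let $\beta=\kappa/4$, and use the coordinate $z$ on $\mathcal N$ in which the metric is $(1+\beta|z|^2)^{-2}|dz|^2$. Write $u=g_x(v)$, where $g_x$ is the orientation preserving isometry sending $0$ to $Q(x)$ and the real unit vector to $e(x)$. The Killing field $g^{-1}dg$ is $\psi+iAz+\beta\bar\psi z^2$. So $du$ and the connection $D=\nabla+\omega$ of $u^*T\mathcal N$ are represented by
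\begin{equation}\label{conn}
P=\nabla^Av+\psi+\beta\bar\psi v^2,\qquad\omega=iA+2\beta\bar\psi v+\Gamma P,\qquad\omega_t=\Gamma\partial_tv,
\end{equation}
where $\Gamma=-2\beta\bar v/(1+\beta|v|^2)$. Equation \eqref{SM} becomes
\begin{equation}\label{eq0}
\partial_tv=i(\operatorname{div}P+\omega\cdot P)=:i\big(\Delta v+\Phi(x,v,\nabla v)\big),\qquad\partial\Phi/\partial(\nabla v)=2\omega .
\end{equation}
Since $Q$ is harmonic, $\nabla^A\cdot\psi=0$. Expanding, with $\Delta_A=\nabla^A\cdot\nabla^A$, we find
\begin{equation}\label{eq}
i\partial_tv+\Delta_Av+\frac\kappa2\big(|\psi|^2v-(\psi\cdot\psi)\bar v\big)+\kappa(v\bar\psi-\bar v\psi)\cdot\nabla^Av+\mathcal C=0 .
\end{equation}
Here $\mathcal C$ is a smooth function of $(v,\nabla v,\psi,A)$ which is at least cubic in $(v,\nabla v)$.

\subsection{The free flow}
Let $q(d)=(1+d)^Ce^{-d/2}$, where $C$ may change from line to line, and let $q*f$ denote radial convolution. Note that $q\in L^4(\HH)$.

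\begin{Lemma}\label{free}
For all $j,n\ge0$ and $0<\delta<\frac14$,
\begin{align}
&|e^{it\Delta}f|\lesssim\langle t\rangle^{-3/2}q*|f|_4,\qquad|\nabla^je^{it\Delta}f|\lesssim|t|^{-3/2}q*|f|\quad(|t|\ge1),\label{f1}\\
&q*\mathbf 1_{\{n\le r\le n+1\}}\lesssim(1+r+n)^Ce^{(n-r)/2},\label{f2}\\
&\|e^{\delta r}q*f\|_{L^\infty}\lesssim\|e^{\delta r}f\|_{L^2},\qquad\|q*f\|_{L^2_-}\lesssim\|f\|_{L^2_+}.\label{f3}
\end{align}
\end{Lemma}
\begin{proof}
By \cite[Proposition 3.1]{AP}, the kernel $s_t^{(N)}$ of $e^{it\Delta}$ on $\mathbb H^N$ is $O(|t|^{-3/2}(1+d)^Ce^{-(N-1)d/2})$ for $|t|\ge1$. Put $\xi=\cosh d$. The explicit formula for the kernel shows that $|\partial_\xi^js_t^{(2)}|=c_j|s_t^{(2+2j)}|$. On radial functions $\Delta=(\xi^2-1)\partial_\xi^2+2\xi\partial_\xi$, so $|\Delta^js_t^{(2)}|\lesssim|t|^{-3/2}q$. Local elliptic estimates give \eqref{f1} for $|t|\ge1$. For $|t|\le1$, the kernel of $(1-\Delta)^{-2}e^{it\Delta}$ is bounded by a multiple of the ground spherical function, hence by $q$.

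In a triangle with sides $a,b,c$ and angle $\vartheta$ opposite to $c$,
\[
\cosh c=\cosh(a-b)\cos^2\tfrac\vartheta2+\cosh(a+b)\sin^2\tfrac\vartheta2 .
\]
Integration in polar coordinates about the origin gives \eqref{f2}. In polar coordinates about $x$ we get $\int q(d(x,x'))^2e^{-2\delta r(x')}dx'\lesssim e^{-2\delta r(x)}$, because $|\vartheta|^{-4\delta}$ is integrable. This is the first bound in \eqref{f3}. The second follows from \eqref{f2} and Schur's test with the function $e^{-r/2}$.
\end{proof}

We also use the Strichartz estimate of \cite{AP} with the admissible pairs $(2,\frac52)$ and $(\infty,2)$. Since $\rho\in L^{10}$, we have $L^2_+\subset L^{5/3}$, and so
\begin{equation}\label{str}
\|f\|_{L^2_tL^{5/2}_x}\lesssim\|f(0)\|_{L^2}+\|(D_t+\Delta)f\|_{L^2_tL^2_++L^1_tL^2_x}.
\end{equation}

\subsection{Non-radiating solutions}
Suppose that $u$ is close to $Q$ outside a fixed ball. We then multiply the coordinate $v$ by a radial cutoff which vanishes on this ball and equals $1$ near infinity, and keep the name $v$. Put $H=(D_t+\Delta)v$. For large $r$, $H$ is given by \eqref{eq}.

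\begin{Definition}
A smooth solution $u$ on $\R\times\HH$ is \emph{non-radiating} if
\begin{itemize}
\item[(N1)] $u-Q$ is bounded in $L^\infty_tH^1$, and each of its derivatives is bounded;
\item[(N2)] $u-Q\to0$ as $r\to\infty$, uniformly in $t$;
\item[(N3)] $e^{-it\Delta}v(t)\rightharpoonup0$ in $L^2$ as $t\to+\infty$ and as $t\to-\infty$.
\end{itemize}
\end{Definition}

Under (N1) and (N2), $H$ is bounded in $L^{4/3}$. So (N3) and \eqref{f1} give
\begin{equation}\label{duh}
v=\mathcal GH,\qquad\mathcal GH(t):=-i\int_{-\infty}^te^{i(t-t')\Delta}H(t')\,dt' .
\end{equation}

\begin{Lemma}\label{limit}
Let $u$ be a solution on $[0,\infty)$ with $u-Q$ bounded in $H^1\cap W^{2,\infty}$, and suppose that
\begin{equation}\label{noesc}
\lim_{R\to\infty}\limsup_{t\to\infty}\sup_{r\ge R}|u(t)-Q|=0 .
\end{equation}
If $t_n\to\infty$ and $u(t_n+\cdot)\to U$ locally uniformly, then $U$ satisfies {\rm(N2)} and {\rm(N3)}.
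\end{Lemma}
\begin{proof}
(N2) is clear. For some $t_0$, $v$ is defined for $t\ge t_0$ and $H$ is bounded in $L^{4/3}$. Let $v_+$ be a weak limit point of $e^{-it\Delta}v(t)$ as $t\to\infty$. For $g\in C_c^\infty$, $T\ge1$ and large $n$, Duhamel's formula and \eqref{f1} give
\begin{align*}
|(e^{iT\Delta}v(t_n-T)-e^{i(t_n-t_0)\Delta}v(t_0),g)|&\lesssim_gT^{-1/2},\\
|(e^{-iT\Delta}v(t_n+T)-e^{it_n\Delta}v_+,g)|&\lesssim_gT^{-1/2}.
\end{align*}
Free waves tend weakly to zero. Let $n\to\infty$ and then $T\to\infty$.
\end{proof}

The next two sections prove the following result.

\begin{Proposition}\label{main}
If $Q$ is admissible with rough boundary data, then every non-radiating solution is independent of $t$.
\end{Proposition}

\section{Proof of Theorem \ref{A}, Part I. Asymptotics at spatial infinity}

Let $u$ be non-radiating. Roughness is not used in this section.

\subsection{Decay and angular regularity}

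\begin{Lemma}\label{ang}
Let $G$ be tame with $\ord G\ge b>\frac12$, and let $f=\mathcal GG$. Then $\ord f\ge\frac12$. If $\ord f\ge a$ and $N\ge b$ is an integer, then
\[
\ord\Omega^jf\ge a-j+\frac jN(b-a),\qquad0\le j\le N .
\]
\end{Lemma}
\begin{proof}
Split $G=\sum_nG_n$ by a smooth radial partition of unity, with $G_n$ supported in $|r-n|\le1$. Let $\frac12<b'<b$. By \eqref{f1}, \eqref{f2} and elliptic estimates, $\mathcal GG_n$ and its derivatives are $O((1+r+n)^Ce^{-b'n}e^{(n-r)/2})$. Summing gives $\ord f\ge\frac12$.

The operator $\Omega^N$ commutes with $\mathcal G$. Applied to $G_n$ it costs $e^{Nn}$, and applied to $\mathcal GG_n$ it costs $e^{Nr}$. Using the first bound for $n\le r$ and the second for $n>r$, we get $\ord\Omega^Nf\ge b-N$. Now interpolate on each circle $r=\mathrm{const}$.
\end{proof}

Put $\bv=(\Omega^jv)_{0\le j\le k}$ and $\bH=(\Omega^jH)_{0\le j\le k}$.

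\begin{Lemma}\label{decay}
We have $\ord\bv\ge\frac12$, $\ord\bH>\frac12$ and $\bv=\mathcal G\bH$.
\end{Lemma}
\begin{proof}
{\bf Step 1. Some decay.} By (N1) and interpolation, $\|v\|_{W^{5,\infty}(B)}\lesssim\|v\|_{L^2(2B)}^{17/18}$ on unit balls $B$. Also $|H|_4\lesssim e^{-r}+|v|_5^3$. Let $M(R)=\sup_{t,\,r\ge R}|v|$. Write $H=H_1+H_2$ with $H_1$ supported in $r\le R+4$ and $H_2$ in $r\ge R+3$. Summing over unit balls,
\[
\|H_1\|_{H^4_+}\lesssim e^{R/8},\qquad\|H_2\|_{W^{4,4/3}}\lesssim e^{-R/4}+M(R)^{4/3}.
\]
By \eqref{duh}, \eqref{f1} and \eqref{f3},
\[
M(5R/4)\le C\big(M(R)^{4/3}+e^{-R/32}\big).
\]
If $c\le\frac3{128}$ and $e^{cR/12}\ge2C$, then $M(R)\le e^{-cR}$ implies $M(5R/4)\le e^{-5cR/4}$. By (N2) these conditions hold for some large $R$ and some $c>0$. Hence $\ord v>0$.

{\bf Step 2. The order $\frac12$.} Since $|v|_5\in L^\infty_tL^3$, the function $e^{\delta r}|H|_4$ is bounded in $L^2$ for $\delta<\min(\frac32\ord v,\frac14)$. By \eqref{f3}, $\ord v\ge\min(\frac32\ord v,\frac14)$, so $\ord v\ge\frac14$. Then $\ord H\ge\frac34$, and Lemma \ref{ang} gives $\ord v\ge\frac12$.

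{\bf Step 3. Angular derivatives.} Suppose the claim holds for $\Omega^iv$ with $i<j\le k$. Lemma \ref{ang}, applied to $\Omega^{j-1}v$, gives $\ord\Omega^jv>-\frac12$. In $\Omega^jH$, the terms containing $\Omega^jv$ or its gradient have coefficients of order at least $1$. The other terms have order at least $\frac12+\sigma$, by \eqref{coef}. So $\ord\Omega^jH>\frac12$. Comparing Fourier coefficients in $\theta$ gives $\Omega^jv=\mathcal G\Omega^jH$, and Lemma \ref{ang} completes the induction.
\end{proof}

\subsection{Tails}
A \emph{multiplier} is a smooth function $\chi(\lambda)$ which is bounded with all its derivatives. We have
\begin{equation}\label{mult}
\|\chi(D_t)f\|_{L^\infty_t}\lesssim\|\chi/(1+\lambda^2)\|_{H^1(\R)}\|f\|_{W^{2,\infty}_t},
\end{equation}
so $\chi(D_t)$ preserves tameness and does not decrease the order. For $\lambda\in[-\infty,\infty]$ define the \emph{local order}
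\[
o_f(\lambda)=\sup_{I}\ \inf_{\operatorname{supp}\chi\subset I}\ord\chi(D_t)f,
\]
where $I$ runs over neighborhoods of $\lambda$. This function is lower semicontinuous. By a partition of unity, $\ord\chi(D_t)f$ is at least the minimum of $o_f$ on the closure of $\operatorname{supp}\chi$ in $[-\infty,\infty]$. In particular $\ord f=\min o_f$. For a bounded function $F(t,\theta)$, we let $\spec F$ be the support in $\lambda$ of its Fourier transform in $t$.

Let $\nu(\lambda)=\sqrt{1/4-\lambda}$, with $\operatorname{Re}\nu\ge0$. For $\lambda_0\le\frac14$ and small $\eta$, consider the bounded functions of $t$ with spectrum in
\[
I_\eta=[\lambda_0-\eta,\lambda_0+\eta]\cap(-\infty,\tfrac14].
\]
On this space the symbol $|\frac14-\lambda|^{1/2}$ defines a bounded operator $\boldsymbol\nu$, with $\boldsymbol\nu^2=\frac14-D_t$. We put $\bs=\frac12+\boldsymbol\nu$. Then
\begin{equation}\label{small}
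\|\bs-s(\lambda_0)\|\lesssim\sqrt\eta .
\end{equation}
At $\lambda_0=\frac14$ these facts follow by scaling, since $|\lambda|^{1/2}$ is locally the Fourier transform of an $L^1$ function and intervals are sets of spectral synthesis. If $\chi$ is supported close enough to $\lambda\in I_\eta$, then $\|\chi(D_t)y^{-\bs}\|\lesssim y^{-s(\lambda)-\epsilon}$ for $y\le1$. Therefore
\begin{equation}\label{lower}
\lambda\in\spec F\subset I_\eta\quad\Longrightarrow\quad\sup_{t,\theta}|y^{\bs}F|\gtrsim_\epsilon y^{s(\lambda)+\epsilon}\quad\text{for all }\epsilon>0,\ y\le1 .
\end{equation}

\begin{Lemma}\label{tail}
Let $(f,\mathbf f,\mathbf G)$ be $(v,\bv,\bH)$ or $(\partial_tv,\partial_t\bv,\partial_t\bH)$. Suppose that $a:=o_{\mathbf f}(\lambda_0)<o_{\mathbf G}(\lambda_0)$. Then $-\infty<\lambda_0\le\frac14$ and $a=s(\lambda_0)$. Moreover, there is $c>0$ such that for small $\eta$ and every $\chi\in C_c^\infty(\lambda_0-\eta,\lambda_0+\eta)$ with $\chi(\lambda_0)\ne0$,
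\begin{equation}\label{exp}
\chi(D_t)f=y^{\bs}F+O^*(y^{a+c})\qquad(y\le1),
\end{equation}
where $F(t,\theta)$ is bounded and $\lambda_0\in\spec F\subset I_\eta$.
\end{Lemma}
\begin{proof}
{\bf Step 1. Reduction to an ODE.} Fix $b\in(a,o_{\mathbf G}(\lambda_0))$. If $\chi$ is supported close to $\lambda_0$, then $\ord\chi(D_t)\mathbf f\ge a-\epsilon$ and $\ord\chi(D_t)\mathbf G\ge b$, with $\epsilon$ as small as we wish. By Lemma \ref{ang}, $y^2\Omega^2\chi(D_t)\mathbf f=O^*(y^{a+c})$ for some $c>0$ independent of $\epsilon$. Put $\varrho=-\log y\ge0$, $w=y^{-1/2}\chi(D_t)\mathbf f$ and $\alpha=a-\frac12\ge0$. After decreasing $c$,
\[
\partial_\varrho^2w-(\tfrac14-D_t)w=g,\qquad\ord g\ge\alpha+c,\qquad\ord w\ge\max(0,\alpha-\epsilon).
\]
We estimate the solution operators of this equation by \eqref{mult}.

Suppose $\operatorname{Re}\nu(\lambda_0)>\alpha$, which includes $\lambda_0=-\infty$. Cut $w$ off near $\varrho=0$ and convolve the equation with the Green function $-e^{-\nu|\varrho|}/2\nu$. This gives $\ord w\ge\alpha+c'$, with $c'>0$ independent of $\chi$, contrary to the definition of $a$. So $\operatorname{Re}\nu(\lambda_0)\le\alpha$.

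The symbols $\cosh\nu\varrho$ and $\nu^{-1}\sinh\nu\varrho$ are entire in $\lambda$. Near $\lambda_0$ they and their first $\lambda$-derivatives are $O(e^{(\operatorname{Re}\nu(\lambda_0)+\epsilon)|\varrho|})$. Hence
\[
W(\varrho)=\int_\varrho^\infty\frac{\sinh\nu(\varrho'-\varrho)}{\nu}(D_t)\,g(\varrho')\,d\varrho'
\]
has order at least $\alpha+c$, and $w_0=w-W$ solves the homogeneous equation. If $\operatorname{Re}\nu(\lambda_0)<\alpha$, solving backward from $\varrho=\infty$ gives $w_0=0$, again a contradiction. So $\operatorname{Re}\nu(\lambda_0)=\alpha$.

{\bf Step 2. No spectrum above $\frac14$.} We may assume here that $\chi\in C_c^\infty(\frac14,\infty)$, after applying a further multiplier. Then $w_0$ extends to all $\varrho\in\R$ with polynomial growth. Let $\Theta=e^{it(\partial_\varrho^2-1/4)}\Theta_0$ with $\widehat\Theta_0\in C_c^\infty(0,\infty)$, and let $m\in\mathbb Z$. The number
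\[
\iint w_0\,\overline\Theta\,e^{-im\theta}\,d\varrho\,d\theta
\]
is independent of $t$. As $t\to+\infty$, $\Theta$ is concentrated in $\varrho\sim t$. So $y^{1/2}\Theta e^{im\theta}$, cut off to $\varrho\ge1$, solves the free equation on $\HH$ with an error in $L^1_t([0,\infty);L^2)$. It is therefore a free wave up to $o(1)$ in $L^2$. Each angular mode of $\chi(D_t)\mathbf f$ is a time convolution of the same mode of $v$, and so has property (N3). The contribution of $W$ tends to zero. Hence the number above is zero.

The same holds for $\widehat\Theta_0\in C_c^\infty(-\infty,0)$, using $t\to-\infty$. So each mode of $w_0$ is a polynomial in $\varrho$, and its spectrum is contained in $\{\frac14\}$. By the choice of $\chi$, $w_0=0$. Thus in general $\spec w_0\subset(-\infty,\frac14]$. It follows that $\lambda_0\le\frac14$ and $a=s(\lambda_0)$.

{\bf Step 3. The expansion.} The function $p=\partial_\varrho w_0+\boldsymbol\nu w_0$ solves $\partial_\varrho p=\boldsymbol\nu p$ and grows subexponentially. So it has no spectrum in $\lambda<\frac14$, and $p=e^{-it/4}p_0(\theta)$. Then $w_0=\varrho p+e^{-\varrho\boldsymbol\nu}w_0(0)$. The last term is bounded, because $e^{-\varrho|\lambda|^{1/2}}$ is the Fourier transform of a probability measure. By (N1), each angular mode of $w_0$ is in $L^2(d\varrho)$. Hence $p=0$.

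This proves \eqref{exp} for the vector $\mathbf f$, with coefficient $w_0(0)$. Its spectrum contains $\lambda_0$, since otherwise $o_{\mathbf f}(\lambda_0)\ge a+c$. The construction commutes with rotations, so the components of $w_0(0)$ are the distributional derivatives $\Omega^jF$ of its first component $F$. Hence $\lambda_0\in\spec F$.
\end{proof}

\section{Proof of Theorem \ref{A}, Part II. Rough boundary data force radiation}

\subsection{The source terms}
By \eqref{coef} and \eqref{eq}, for large $r$ the source $\bH$ is a sum of terms of four types:
\begin{itemize}
\item[(T1)] complex-linear in $(\bv,\nabla\bv)$, with coefficients of order at least $\sigma$;
\item[(T2)] linear in $\bar\bv$, with coefficients of order at least $1+\sigma$;
\item[(T3)] quadratic, with coefficients of order at least $\sigma$;
\item[(T4)] at least cubic, with bounded coefficients.
\end{itemize}
The coefficients in (T1)--(T3) do not depend on $t$. Write $\psi=\psi_\theta d\theta+\psi_ydy$, and put $\Xi=y\,\Omega^k\psi_y$ and $\Xi'=y\,\Omega^k\psi_\theta$. In the last component $\Omega^kH$, the terms of types (T2) and (T3) add up to
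\begin{equation}\label{Mdef}
\mathcal M=\kappa y(\psi_\theta\Xi'+\psi_y\Xi)\bar v-\kappa(v\bar\Xi-\bar v\Xi)\,y\partial_yv,
\end{equation}
plus terms (T2) with coefficients of order at least $2$, plus terms (T3) with coefficients of order at least $1$. Here we used that $\Omega v$ is a component of $\bv$.

Let $\ell\to\infty$ along the sequence in \eqref{rough}, and put $h=1/\ell$, $Y=y/h$ and $\Pi^\pm=\Pi^\pm_\ell$. These operators are uniformly bounded on $L^\infty(\mathbb S^1)$, and
\begin{equation}\label{comm}
\|[\Pi^\pm,g]\|\lesssim h^{1/2}\|\Omega g\|_{L^\infty},\qquad\|(\Omega^2+\ell^2)\Pi^\pm\|\lesssim\ell^{3/2}.
\end{equation}
Set $\gamma^\pm(\theta)=\langle\Pi^\pm\varphi^{(k)},\mathcal E|_{y=0}\rangle$. At $y=0$ we have $\varphi'+iJ\varphi'=\bar\psi_\theta\mathcal E$. So \eqref{rough} gives, uniformly in $\theta$,
\begin{equation}\label{gam}
h^{\sigma+o(1)}\le|\gamma^\pm|\lesssim h^\sigma,\qquad|\psi_\theta(0,\theta)|\gtrsim1 .
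\end{equation}

\begin{Lemma}\label{Xi}
For $y\le1$, up to errors $O(h^{1/2}(Y^\sigma+Y))$,
\[
\Pi^\pm\Xi=-\gamma^\pm Ye^{-Y},\qquad\Pi^\pm\bar\Xi=-\overline{\gamma^\mp}\,Ye^{-Y},\qquad\Pi^\pm\Xi'=\pm i\gamma^\pm Ye^{-Y}.
\]
\end{Lemma}
\begin{proof}
Let $\phi$ be the Euclidean harmonic extension of $\varphi^{(k)}$. By the harmonic map equation, the Euclidean Laplacian of $\Omega^kQ-\phi$ is $O(y^{\sigma-1})$. The barrier $y-y^{1+\sigma}$ shows that $\Omega^kQ-\phi=O(y)$, so its Euclidean gradient is bounded. Therefore
\[
\Xi=\langle y\partial_y\phi,\mathcal E|_{y=0}\rangle+O(y),\qquad\Xi'=\langle y\partial_\theta\phi,\mathcal E|_{y=0}\rangle+O(y).
\]
Commuting $\Pi^\pm$ with $\mathcal E$ costs $O(h^{1/2}y^\sigma)$. The harmonic extension has symbol $e^{-|m|y}$, and replacing $m$ by $\pm\ell$ in $y\partial_y\phi$ and $y\partial_\theta\phi$ costs $O(h^{1/2}Y)$.
\end{proof}

\subsection{An orthogonality relation}
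Let $\mathcal K(\lambda,Y)=Y^{1/2}K_{\nu(\lambda)}(Y)$, where $K_\nu$ is the Macdonald function. It is real for real $\lambda$, entire in $\lambda$, and solves
\[
(\lambda+Y^2\partial_Y^2-Y^2)\mathcal K=0 .
\]
For $\lambda$ in a compact subset of $(0,\infty)$, the functions $\mathcal K$, $Y\partial_Y\mathcal K$ and their $\lambda$-derivatives are $O(e^{-Y/2})$. By \cite[6.621.3]{GR}, for $b>|\operatorname{Re}\nu|$,
\begin{equation}\label{bessel}
\int_0^\infty Y^{b-1}e^{-Y}K_\nu(Y)\,dY=\frac{\sqrt\pi\,\Gamma(b+\nu)\Gamma(b-\nu)}{2^b\,\Gamma(b+\frac12)}\ne0 .
\end{equation}
Given $\chi\in C_c^\infty(0,\infty)$, define
\[
\Lambda^\pm[G](t,\theta)=\int_0^{1/h}\mathcal K(D_t,Y)\chi(D_t)\Pi^\pm G(t,hY,\theta)\,\frac{dY}{Y^2}.
\]
Clearly $\Lambda^\pm[G]=O(h^b)$ if $1<b<\ord\chi(D_t)G$. When $G$ is the source of a function that decays fast, we gain half a power.

\begin{Lemma}\label{orth}
If $U$ is tame and $1<b<\ord\chi(D_t)U$, then $\Lambda^\pm[(D_t+\Delta)U]=O(h^{b+1/2})$.
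\end{Lemma}
\begin{proof}
By \eqref{comm}, on $\chi(D_t)\Pi^\pm U$ we may replace $D_t+\Delta$ by $D_t+Y^2\partial_Y^2-Y^2$, with an error $O(h^{1/2}Y^2y^b+y^{b+2})$. Integrate by parts twice in $Y$. The integral vanishes by the equation for $\mathcal K$. The boundary term at $Y=0$ vanishes because $b>1$, and the one at $Y=1/h$ is exponentially small.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Let $a=\ord\bv\ge\frac12$, and put $z=\partial_tv$, $\bz=\partial_t\bv$ and $a'=\ord\bz\ge a$. By (T1)--(T4),
\[
\ord\bH\ge a+\sigma,\qquad\ord\partial_t\bH\ge a'+\sigma .
\]
We show that the cases $a<1$ and $1\le a\le a'<\infty$ are impossible.

\medskip
{\bf Case 1. $a<1$.} By Lemma \ref{tail}, $o_\bv$ takes its minimum $a$ only at the frequency $\lambda_*\in(0,\frac14]$ with $s(\lambda_*)=a$. Since $\sigma<\frac12\le a<1$, the terms (T2) and (T4) have order greater than $2a+\sigma$. Hence
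\[
o_\bH(\lambda)\ge\min(\sigma+o_\bv(\lambda),\,2a+\sigma).
\]
If $o_\bv(\lambda)<2a+\sigma$ for some $\lambda>\lambda_*$, then Lemma \ref{tail} gives $o_\bv(\lambda)=s(\lambda)<a$, which is absurd. So $o_\bv\ge2a+\sigma$ on $(\lambda_*,\infty]$.

Fix $\chi\in C_c^\infty(\lambda_*,\infty)$ equal to $1$ near $2\lambda_*$. The terms (T1) contribute $O^*(y^{2a+2\sigma})$ to $\chi(D_t)\Omega^kH$. Applying Lemma \ref{orth} to $U=\Omega^kv$, we obtain
\[
\Lambda^+\big[(v\bar\Xi-\bar v\Xi)y\partial_yv\big]=O(h^{2a+\sigma+c}).
\]
Here and below $c>0$ is independent of $h$ and may decrease from line to line. The functions $vy\partial_yv$, $\bar vy\partial_yv$ and their $\Omega$-derivatives have order at least $2a$. So by \eqref{comm} we may let $\Pi^+$ act on $\Xi$ and $\bar\Xi$ alone, and use Lemma \ref{Xi}. The errors are $O(h^{2a+1/2-\epsilon})$, which is acceptable because $\sigma<\frac12$.

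Let $\eta$ be small. By Lemma \ref{tail}, with a multiplier equal to $1$ near $\lambda_*$,
\[
v=y^\bs F+O^*(y^{a+c}),\qquad\lambda_*\in\spec F\subset[\lambda_*-\eta,\lambda_*+\eta],
\]
where $c$ now depends on $\eta$. Put $F_h=h^\bs F$, so that $y^\bs F=Y^\bs F_h$. The leading part of $\bar vy\partial_yv$ has spectrum in $[-2\eta,2\eta]$, and is annihilated by $\chi(D_t)$. The leading part of $vy\partial_yv$ has spectrum within $2\eta$ of $2\lambda_*$. We are left with
\[
\overline{\gamma^-}\int_0^\infty\mathcal K(D_t,Y)\big[(Y^\bs F_h)(\bs Y^\bs F_h)\big]e^{-Y}\frac{dY}Y=O(h^{2a+\sigma+c}).
\]
By \eqref{small} and dominated convergence, the integral equals
\[
aF_h^2\int_0^\infty\mathcal K(2\lambda_*,Y)Y^{2a-1}e^{-Y}dY+o_{\eta\to0}(1)\|F_h\|_{L^\infty}^2,
\]
uniformly in $h$. The last integral is not zero, by \eqref{bessel}. Fix $\eta$ small enough and use \eqref{gam}. We get $\|F_h\|_{L^\infty}\lesssim h^{a+c}$ for some $c>0$, along our sequence of $h$. This contradicts \eqref{lower}.

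\medskip
{\bf Case 2. $a\ge1$ and $a'<\infty$.} Now $\partial_t$ of the terms (T2)--(T4) has order at least $a'+1+\sigma$. Since $s(\lambda)<1$ for $\lambda>0$, the argument of Case 1 gives
\begin{equation}\label{pos}
o_\bz(\lambda)\ge a'+1+\sigma\qquad\text{for }\lambda\in(0,\infty].
\end{equation}

{\bf Step 1. An identity at positive frequencies.} Let $\chi\in C_c^\infty(0,\infty)$. By \eqref{pos}, $\chi(D_t)\partial_t(\Omega^kH-\mathcal M)=O^*(y^{a'+1+2\sigma})$. Apply Lemma \ref{orth} to $U=\Omega^kz$, and use \eqref{comm} and Lemma \ref{Xi} in \eqref{Mdef}. For $0<c_0<\min(\sigma,\frac12-\sigma)$ we get
\begin{multline*}
\int_0^{1/h}\mathcal K(D_t,Y)\chi(D_t)\partial_t\Big\{\gamma^\pm\big[y(\pm i\psi_\theta-\psi_y)\bar v-\bar vy\partial_yv\big]\\
+\overline{\gamma^\mp}\,vy\partial_yv\Big\}e^{-Y}\frac{dY}Y=O(h^{a'+1+\sigma+c_0}).
\end{multline*}
The term $vy\partial_yv$ can be dropped. Indeed, let $\lambda_1=\frac13\inf\operatorname{supp}\chi$ and write $v=v_1+v_2$, with $\spec v_1\subset(-\infty,\lambda_1]$ and $\spec v_2\subset[\lambda_1/2,\infty)$. Then $\chi(D_t)$ annihilates $v_1y\partial_yv_1$. By \eqref{pos}, $\ord v_2\ge a'+1+\sigma$.

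Divide by $\gamma^\pm$ and subtract the two identities. Only the term containing $\psi_\theta=\psi_\theta(0,\theta)+O(y)$ survives. By \eqref{gam}, for a slightly smaller $c_0>0$, still independent of $\chi$,
\begin{equation}\label{conj}
\int_0^{1/h}\mathcal K(D_t,Y)\chi(D_t)\bar z(t,hY,\theta)\,e^{-Y}dY=O(h^{a'+c_0}).
\end{equation}

{\bf Step 2. A tail at a negative frequency.} By Lemma \ref{tail}, $a'=s(\lambda_0)$ for some $\lambda_0\le0$. For a real multiplier $\chi_0$ equal to $1$ near $\lambda_0$, we have
\[
\chi_0(D_t)z=y^\bs F+O^*(y^{a'+c_1}),\qquad\lambda_0\in\spec F,\qquad0<c_1\le c_0 .
\]
We claim that there is $\mu\in\spec F$ with $\mu<0$ and $s(\mu)<a'+c_1$.

If $\lambda_0<0$, take $\mu=\lambda_0$. Suppose $\lambda_0=0$, so that $a'=1$. If $0$ were isolated in $\spec F$, then after shrinking $\chi_0$ we would have $\chi_0(D_t)z=yF(\theta)+O^*(y^{1+c_1})$ with $F\ne0$. This is impossible, since $z=\partial_tv$ has mean zero in time. So $\spec F$ contains points $\mu\ne0$ arbitrarily close to $0$. They are negative, by \eqref{lower} and $\ord z\ge1$. This proves the claim.

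{\bf Step 3. Contradiction.} Let $\chi_1$ be real and supported near $\mu$, with $\chi_1(\mu)=1$. Take $\chi(\lambda)=(\chi_0\chi_1)(-\lambda)$ in \eqref{conj}, and conjugate. We obtain
\[
(\chi_1m)(D_t)h^\bs F=O(h^{s(\mu)+c}),\qquad m(\lambda)=\int_0^\infty\mathcal K(-\lambda,Y)Y^{s(\lambda)}e^{-Y}dY .
\]
By \eqref{bessel}, $m(\mu)\ne0$, so $\mu\in\spec(\chi_1m)(D_t)F$. This contradicts \eqref{lower}.

\medskip
{\bf Case 3. $a'=\infty$.} Put $\zeta=\partial_tu-iJ\partial_tu\in\mathbb C^3$, so that $J\zeta=i\zeta$. Differentiating \eqref{SM} in $t$ gives $\widetilde\nabla_t\zeta=i\widetilde\nabla^j\widetilde\nabla_j\zeta+O(|du|^2|\zeta|)$. Passing to derivatives in $\R^3$ and using Lemma \ref{decay},
\[
|(D_t+\Delta)\zeta|\lesssim\rho|\zeta|_1 .
\]
Also, $\zeta$ and its derivatives decay faster than every exponential, uniformly in $t$. Let $f=e^{\tau\mm}\vartheta(t/T)\zeta$, with $\vartheta\in C_c^\infty(\R)$ equal to $1$ near $0$. Split $L_\tau=e^{\tau\mm}(D_t+\Delta)e^{-\tau\mm}$ into its symmetric and skew parts. Their commutator gives, with norms in $L^2(\R\times\HH)$,
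\[
\|L_\tau f\|^2\ge\iint4\tau\nabla^2\mm(\nabla f,\nabla\bar f)+4\tau^3\nabla^2\mm(\nabla\mm,\nabla\mm)|f|^2-\tau\Delta^2\mm|f|^2 .
\]
Since $\Delta\mm\ge\frac12$, integration by parts gives $\tau\|g\|^2\lesssim\|\nabla g\|^2+\tau^2\||\nabla\mm|g\|^2$. We apply this to $g=\rho f$ and use \eqref{convex}. For large $\tau$,
\[
\tau\|\rho\nabla f\|^2+\tau^3\|\rho|\nabla\mm|f\|^2+\tau^2\|\rho f\|^2\lesssim\|L_\tau f\|^2 .
\]
On the other hand,
\[
\|L_\tau f\|^2\lesssim\|\rho\nabla f\|^2+\tau^2\|\rho|\nabla\mm|f\|^2+\|\rho f\|^2+C_\tau T^{-1}.
\]
Fix $\tau$ large and let $T\to\infty$. Then $\zeta=0$, and Proposition \ref{main} is proved.\qed

\section{Asymptotic behavior of large solutions}

\begin{proof}[Proof of Theorem \ref{A}]
Boundedness gives (N1). Together with precompactness it gives (N2). Since $\{v(t)\}$ is precompact in $L^2$ and $e^{-it\Delta}\to0$ weakly, (N3) holds. Apply Proposition \ref{main}.
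\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathcal O$ be the set of limits of $u(t_n+\cdot)$, $t_n\to\infty$, in $C^\infty_{loc}(\R\times\HH)$. It is nonempty, compact and invariant under time translation. Its elements are bounded solutions on $\R$, and so conserve energy.

(i) The energy is lower semicontinuous on $\mathcal O$, so it attains its minimum at some $U$. Given times $t_n'\in\R$, a subsequence of $U(t_n'+\cdot)$ converges to some $U'\in\mathcal O$. We have $E(U')\ge E(U)=E(U(t_n'))$, so no energy is lost at infinity and $dU(t_n')\to dU'(0)$ in $L^2$. By the Poincar\'e inequality on $\HH$, $U(t_n')-U'(0)\to0$ in $L^2$. Thus $U$ has a precompact orbit, and $U\in\mathcal H_Q$ by Theorem \ref{A}.

(ii) If the second alternative fails, then \eqref{noesc} holds. By Lemma \ref{limit} and Proposition \ref{main}, $\mathcal O\subset\mathcal H_Q$. By \eqref{noesc}, locally uniform convergence of $u(t_n)$ is uniform. This gives \eqref{conv}.
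\end{proof}

\section{Morawetz estimates and a damped linear flow}

\begin{Lemma}\label{mor}
Let $D$ be a unitary connection on a line bundle over $[t_0,t_1]\times\HH$, whose space-time curvature is bounded by a function $\mathcal F$. If $\mathbf D_tZ=iD^jD_jZ+f$, where $\mathbf D_t$ is the covariant time derivative, then
\begin{align}
\frac d{dt}\|DZ\|_{L^2}^2&\lesssim\int(|Df|+\mathcal F|Z|)|DZ|,\label{en}\\
\|\rho DZ\|^2_{L^2_{t,x}}&\lesssim\sup_t|\mathcal I|+\|\rho Z\|^2_{L^2_{t,x}}+\iint(|f|+\mathcal F|Z|)(|Z|+|DZ|),\label{mo}
\end{align}
where $\mathcal I=\operatorname{Im}\int\bar Z\,\nabla\mm\cdot DZ$.
\end{Lemma}
\begin{proof}
For \eqref{en}, differentiate and commute $\mathbf D_t$ with $D$. In the same way,
\[
\frac{d\mathcal I}{dt}=\int2\nabla^2\mm(DZ,\overline{DZ})-\tfrac12\Delta^2\mm|Z|^2+O\big((|f|+\mathcal F|Z|)(|Z|+|DZ|)\big),
\]
and \eqref{mo} follows from \eqref{convex}.
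\end{proof}

\begin{Lemma}\label{smooth}
If $\partial_tV=i\Delta_AV+G$ and $V(t_0)=0$, then, uniformly on intervals $[t_0,t_1]$,
\[
\|V\|_{L^2_tH^{17}_-}\lesssim\|G\|_{L^2_tH^{16}_+}+\|V\|_{L^2_tL^2_-}.
\]
The same holds with $A$ replaced by $0$.
\end{Lemma}
\begin{proof}
By density we may assume that $G$ is smooth. Let $L=1-\Delta_A$ and $L_\rho=\rho L\rho^{-1}$. Then $L_\rho-L$ is of first order with bounded coefficients, and $\operatorname{Re}(L_\rho g,g)\ge\frac12\|g\|^2_{L^2}$. The integral formula for the square root gives
\[
\rho L^{1/2}\rho^{-1}-L^{1/2}=\frac1\pi\int_0^\infty\mu^{1/2}(L_\rho+\mu)^{-1}(L_\rho-L)(L+\mu)^{-1}d\mu .
\]
The integrand has norm $O(\mu^{1/2}(1+\mu)^{-2})$ from $H^1$ to $L^2$. So $L^{1/2}$ maps $H^1_-$ to $L^2_-$.

Put $Z=\Delta_A^8V$ and $f=\Delta_A^8G$. By interpolation $|\mathcal I|\lesssim(L^{1/2}Z,Z)$, and
\[
\frac d{dt}(L^{1/2}Z,Z)=2\operatorname{Re}(f,L^{1/2}Z)\lesssim\|f\|_{L^2_+}\|Z\|_{H^1_-}.
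\]
Since $\mathcal F\lesssim\rho^2$, \eqref{mo} gives $\|Z\|_{L^2_tH^1_-}\lesssim\|f\|_{L^2_tL^2_+}+\|Z\|_{L^2_tL^2_-}$. Elliptic estimates and interpolation finish the proof.
\end{proof}

Write \eqref{eq} as $\partial_tv=\mathcal A_0v+iN(v)$, where $\mathcal A_0$ is the real-linear part. For a large parameter $\Lambda$, set
\[
B=C_0\,\rho\,e^{\Delta/\Lambda^2}\rho,\qquad C_0=1+\|\psi/\rho\|_{L^\infty}^2,\qquad\mathcal A=\mathcal A_0-B .
\]
The operator $B$ maps $H^j_-$ to $H^j_+$ uniformly in $\Lambda$. It maps $L^2_-$ to $H^j_+$ with norm $O(\Lambda^j)$. Since $0\le1-e^{\Delta/\Lambda^2}\le-\Delta/\Lambda^2$,
\begin{equation}\label{damp}
\operatorname{Re}(\mathcal Ag,g)\le-\|g\|^2_{L^2_-}+C_0\Lambda^{-2}\|g\|^2_{H^1_-}.
\end{equation}
Suppose $\partial_tV=\mathcal AV+G$ and $V(t_0)=0$. Lemma \ref{smooth} holds for this equation too, by interpolation, with a constant independent of $\Lambda$. The $L^2$ identity and \eqref{damp} give
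\[
\|V\|^2_{L^2_tL^2_-}\lesssim\Lambda^{-2}\|V\|^2_{L^2_tH^1_-}+\|G\|^2_{L^2_tL^2_+}.
\]
So for large $\Lambda$,
\begin{equation}\label{L2}
\|V\|_{L^2_tH^{17}_-}\lesssim\|G\|_{L^2_tH^{16}_+}.
\end{equation}

We need a version of \eqref{L2} for sources that do not decay in time. Let $I_j=[j,j+1]$ and
\[
[G]=\sup_{j\in\mathbb Z}\|G\|_{L^2(I_j;H^{16}_+)},\qquad\mathcal X=\{\mathcal GG:[G]<\infty\},\qquad\|\mathcal GG\|_{\mathcal X}=[G].
\]

\begin{Proposition}\label{unif}
For $V\in\mathcal X$ and large $\Lambda$,
\[
\sup_j\|V\|_{L^2(I_j;H^{17}_-)}+\sup_t\|V\|_{C^{10}_+}\lesssim\|V\|_{\mathcal X}\lesssim[\partial_tV-\mathcal AV].
\]
If $[G]<\infty$ and $G=0$ for $t<0$, the solution of $\partial_tV=\mathcal AV+G$ which vanishes for $t<0$ belongs to $\mathcal X$.
\end{Proposition}
\begin{proof}
The norm of $\mathcal G$ from $L^2(I_{j'};H^{16}_+)$ to $L^2(I_j;H^{17}_-)$ is $O(\langle j-j'\rangle^{-3/2})$. For $|j-j'|\le1$ this is Lemma \ref{smooth} with $A=0$, and otherwise it follows from \eqref{f1} and \eqref{f3}. These two estimates, applied to $\Delta^lG$ with $l\le6$, also give the bound in $C^{10}_+$. This proves the first inequality.

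For the second we use Sj\"ostrand's localization argument \cite{Sj}. Let $V=\mathcal GG$ and $\mathcal T=i(\mathcal A-i\Delta)\mathcal G$. Then $(1-\mathcal T)G=i(\partial_tV-\mathcal AV)$. By \eqref{L2}, in the norm of $L^2_tH^{16}_+$, we have $\|G'\|\lesssim\|(1-\mathcal T)G'\|$ for all $G'$ with compact support in time. Let $\vartheta_n$ be multiplication by $(1-|j-n|/R)_+$ on $I_j$, and put $S=\sup_n\|\vartheta_nG\|<\infty$. The norm of $G$ on any interval of length $2R+1$ is $O(S)$. Summing over the block diagonals of $\mathcal T$,
\[
\|[\vartheta_n,\mathcal T]G\|\lesssim\sum_{d\ge1}d^{-3/2}\min(1,d/R)\,S\lesssim R^{-1/2}S .
\]
Hence $S\lesssim R^{1/2}[(1-\mathcal T)G]+R^{-1/2}S$. Fixing $R$ large gives the second inequality.

For the last assertion, truncate $G$ to $t\le T$. The solution is then in $\mathcal X$ by \eqref{L2}, with a bound independent of $T$. Let $T\to\infty$.
\end{proof}

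\section{Proof of Theorem \ref{C}}

\subsection{Bootstrap}

\begin{Proposition}\label{boot}
Let $\epsilon$ be small, and let $v\in C([0,T];H^\infty)$ solve \eqref{eq} with $\|v(0)\|_{H^7}+\|v\|_{L^\infty_tL^2}\le\epsilon$. Then $v=V+w$ on $[0,T]$, where, uniformly in $T$,
\[
\|V\|_{\mathcal X}+\|w\|_{L^\infty_tH^7}+\|w\|_{L^2_tW^{4,\infty}}\lesssim\epsilon .
\]
\end{Proposition}
\begin{proof}
{\bf Step 1. The localized part.} Each term of $\nabla^jN(V)$, $j\le16$, contains at least three factors $\nabla^iV$, or two such factors and a coefficient $O(\rho^2)$. All have $i\le17$, and at most one has $i>10$. Put the factor of highest order in $L^2_-$ and the others in $C^0_+$. On a small ball of $\mathcal X$ this gives
\begin{equation}\label{NL}
[N(V)-N(V')]\lesssim(\|V\|_{\mathcal X}+\|V'\|_{\mathcal X})\|V-V'\|_{\mathcal X}.
\end{equation}
By Proposition \ref{unif} and the contraction principle, the equation
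\[
\partial_tV=\mathcal AV+iN(V)+\mathbf 1_{[0,T]}Bv
\]
has a solution which vanishes for $t\le0$, with $\|V\|_{\mathcal X}\le C_\Lambda\epsilon$. This solution is continuous in $H^{16}$, and its restriction to $[0,T']$ depends only on $v|_{[0,T']}$. We take $\epsilon$ so small that $|V|_{10}\le\rho$. The implicit constants in Steps 2 and 3 are then independent of $\Lambda$.

{\bf Step 2. High derivatives of the remainder.} The function $w=v-V$ has $w(0)=v(0)$ and solves
\begin{equation}\label{weq}
\partial_tw=i\Delta w+i\big(\Phi(x,v,\nabla v)-\Phi(x,V,\nabla V)\big)-Bw .
\end{equation}
Let $\alpha(t)=\|w(t)\|_{W^{4,\infty}}$. On $[0,T']\subset[0,T]$ put
\[
E_j=\|w\|_{L^\infty_tH^j},\quad S_j=\|w\|_{L^2_tH^j_-},\quad N_j=E_j+S_j,\quad\mathcal S=\|\alpha\|_{L^2_t}.
\]
Assume as a bootstrap hypothesis that $N_7+\mathcal S$ is small. Note that $\alpha\lesssim E_7$.

Expand the difference of the $\Phi$'s in $(w,\nabla w)$. The linear terms have coefficients $O(\rho^2)$, the quadratic terms have coefficients $O(\rho)$, and the remaining terms have bounded coefficients. The same holds for the derivatives of the coefficients up to order $7$. After at most seven differentiations, at most one factor carries more than four derivatives of $w$. Let $Z=\Delta^3w$, and let $D$ be the connection \eqref{conn} of the map $u$. By \eqref{eq0}, the terms of highest order in $\Delta^3$ of the difference are $2\omega\cdot\nabla Z$. The functions $|\omega|_2$, $|\omega_t|_1$ and the curvature are $O(\rho^2+\alpha^2)$. Therefore
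\[
\mathbf D_tZ=iD^jD_jZ+f-\Delta^3Bw,\qquad|f|_i\lesssim(\rho^2+\alpha^2)|w|_{6+i}\quad(i=0,1).
\]
Lemma \ref{mor} and elliptic estimates give
\[
E_7^2\lesssim\epsilon^2+E_6^2+S_7^2+\mathcal S^2E_7^2,\qquad S_7^2\lesssim E_6E_7+S_6S_7+\mathcal S^2E_7^2 .
\]
Interpolating $N_6$ between $N_0$ and $N_7$, we get
\begin{equation}\label{b1}
N_7\lesssim\epsilon+N_0 .
\end{equation}
Apply \eqref{str} to $w$ and $Z$, and use $W^{6,5/2}\subset W^{4,\infty}$. This gives
\begin{equation}\label{b2}
\mathcal S\lesssim\epsilon+S_7+\mathcal S^2E_7\lesssim\epsilon+N_7 .
\end{equation}

{\bf Step 3. The $L^2$ estimate.} We have $\partial_tw=\mathcal Aw+i(N(v)-N(V))$ and
\[
|N(v)-N(V)|\lesssim\big((C_\Lambda\epsilon+\alpha)\rho^2+\alpha^2\big)|w|_1 .
\]
By \eqref{damp},
\begin{equation}\label{b3}
N_0^2\lesssim\epsilon^2+(\Lambda^{-2}+C_\Lambda\epsilon+N_7+\mathcal S^2)N_7^2 .
\end{equation}
Choose $\Lambda$ large, and then $\epsilon$ small. Inequalities \eqref{b1}--\eqref{b3} give $N_7+\mathcal S\lesssim\epsilon$. The proposition follows by continuity in $T'$.
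\end{proof}

\subsection{Global existence}
Let $\epsilon=\|u_0-Q\|_{H^7}$, and let $v$ be the local solution from Lemma \ref{local}. We have $E(u)=\frac12\int(1+\beta|v|^2)^{-2}|P|^2$. Since $Q$ is a critical point, $E(u)-E(Q)$ is half the second variation at $v$, up to $O(\|v\|_{L^\infty}\|v\|^2_{H^1})$. By strict stability it is comparable to $\|v\|_{H^1}^2$ as long as $\|v\|_{L^\infty}$ is small. Conservation of energy then gives $\|v\|_{H^1}\lesssim\epsilon$, and Proposition \ref{boot} gives $\|v\|_{W^{4,\infty}}\lesssim\epsilon$.

By continuity these bounds hold on the whole interval of existence. The $H^7$ norm of $V+w$ is bounded on bounded time intervals. So the solution is global, by Lemma \ref{local}. Negative times are treated by a reflection of the target.

\subsection{Convergence to the harmonic map}
Now let the boundary data be rough. The decomposition $v=V+w$ holds on $[0,\infty)$. Since $w\in L^2_tL^\infty_x\cap L^\infty_tH^7$ and $\partial_tw$ is bounded, $w(t)\to0$ in $W^{4,\infty}$.

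Let $t_n\to\infty$. By Proposition \ref{unif}, a subsequence of $V(t_n+\cdot)$ converges in $W^{4,\infty}$, locally uniformly in $t$, to some $V_\infty\in\mathcal X$ with $\|V_\infty\|_{\mathcal X}\lesssim\epsilon$. The limit solves \eqref{eq} on $\R$ and is bounded in $H^1$. By Lemma \ref{limit} it satisfies (N2) and (N3).

We check (N1). Let $X$ be a difference quotient of $V_\infty$ in time. By Proposition \ref{unif} and \eqref{NL},
\[
\|X\|_{\mathcal X}\lesssim[BX]+\epsilon\|X\|_{\mathcal X}\lesssim\sup_j\|X\|_{L^2(I_j;L^2_-)}+\epsilon\|X\|_{\mathcal X}.
\]
The first term on the right is bounded uniformly in the step size, by the equation. So $\partial_tV_\infty\in\mathcal X$. The same argument gives $\partial_t^jV_\infty\in\mathcal X$ for all $j$ by induction, with the same $\epsilon$, because the additional terms involve only time derivatives of lower order. Elliptic regularity in \eqref{eq} then bounds all derivatives of $V_\infty$.

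By Proposition \ref{main}, $V_\infty$ is independent of $t$. Pair \eqref{eq} with $V_\infty$. Strict stability gives $\|V_\infty\|^2_{H^1}\lesssim\epsilon\|V_\infty\|^2_{H^1}$, so $V_\infty=0$. Since $t_n$ was arbitrary, $\|v(t)\|_{L^\infty}\to0$.\qed

\section{Appendix A. Rough boundary data}

\begin{proof}[Proof of Proposition \ref{generic}]
Let $\varphi_0$ be a smooth immersion and $\varphi=\varphi_0\circ\Theta$, where $\Theta(\theta)-\theta$ is periodic and small in $C^{k,\sigma}$. Then $\varphi^{(k)}-\varphi_0'(\Theta)\Theta^{(k)}$ is bounded in $C^1$. By \eqref{comm},
\[
\Pi^+_\ell\varphi^{(k)}=\varphi_0'(\Theta)\,\Pi_\ell^+\Theta^{(k)}+O(\ell^{-1/2}).
\]
Hence the left side $m_\ell(\varphi)$ of \eqref{rough} satisfies
\[
m_\ell(\varphi)\ge c\min_\theta|\Pi^+_\ell\Theta^{(k)}|-C\ell^{-1/2}.
\]
For the lacunary series in the statement, $|\Pi^+_\ell\Theta^{(k)}|=\frac12|\epsilon|\ell^{-\sigma}$ when $\ell=2^j$ is large. Since $\sigma<\frac12$, that map is rough.

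For $j\ge1$, let $\mathcal U_j$ be the set of $\varphi$ such that $m_\ell(\varphi)>\ell^{-\sigma-1/j}$ for some $\ell\ge j+3$. This set is open, and $\bigcap_j\mathcal U_j$ consists of rough maps. Take $\Theta=\theta+\ell^{-k-\sigma}(\log\ell)^{-1}\cos\ell\theta$. Then $\varphi\in\mathcal U_j$ for large $\ell$, and $\varphi\to\varphi_0$ in $C^{k,\sigma}$ as $\ell\to\infty$. Smooth immersions are dense among smooth curves in a surface, so $\mathcal U_j$ is dense. Baire's theorem finishes the proof.
\end{proof}

\section{Appendix B. Local theory}

The following standard lemma (compare \cite{Li,LLOS}) is included for completeness.

\begin{Lemma}\label{local}
If $v_0\in H^\infty$ and $\|v_0\|_{L^\infty}\le\frac12$, then \eqref{eq} has a unique local solution in $C_tH^\infty$. It can be continued as long as $\|v\|_{L^\infty}\le1$ and $\|v\|_{H^7}$ stays bounded.
\end{Lemma}
\begin{proof}
Replace the factor $i$ in \eqref{eq0} by $i+\delta$, with $0<\delta\le1$. The equation becomes semilinear parabolic and is locally solvable in $H^\infty$. For $l\ge3$, the function $Z=\Delta^lv$ solves $\mathbf D_tZ=(i+\delta)D^jD_jZ+f$, with
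\[
\|f\|_{H^1}\le C(\|v\|_{W^{l+1,\infty}})\|v\|_{H^{2l+1}}.
\]
The term with $\delta$ is dissipative, so \eqref{en} still holds. For $l=3$ it gives a bound in $H^7$ on an interval independent of $\delta$. Induction on $l$ and Gronwall's inequality bound the higher norms on any interval where the $H^7$ norm is bounded. Let $\delta\to0$.

The difference $w$ of two solutions satisfies $\mathbf D_tw=iD^jD_jw-i\Gamma\nabla w\cdot\nabla w+O(|w|)$. Integration by parts gives $\|\nabla w\|^2_{L^4}\lesssim\|w\|_{L^2}\|\nabla^2w\|_{L^\infty}$. Uniqueness then follows from the $L^2$ identity and Gronwall's inequality.
\end{proof}

\end{document}
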